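\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\newtheorem{defn}[prop]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\scshape Optimal Estimates in Lin's Theorem with Symmetries and the Obstruction for Three Almost Commuting Matrices}
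\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a matrix $A$ with any collection of phase symmetries is within $C\sqrt{n\|[A^*,A]\|}$ of a normal matrix with the same symmetries, where $n$ is the number of rotations of the plane that the symmetries generate. The dependence on both $n$ and the commutator is optimal. The symmetry maps need not commute and $A$ need not be invertible. We also remove the square root from Herrera's symmetry bootstrap in every von Neumann algebra.

The method extends beyond pairs. Three or four real symmetric matrices with commutators of norm at most $\delta$ are within $C\delta^{1/2}$ of commuting real symmetric matrices, which is false for five. For three self-adjoint matrices with any finite point group, the index of the spectral localizer is the only obstruction to having nearby commuting matrices with the same symmetries. This covers all ten Altland--Zirnbauer classes in 2D.
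\end{abstract}

\section{Introduction}

By Lin's theorem \cite{Lin}, a contraction $A\in M_N(\C)$ with small self-commutator is close to a normal matrix, uniformly in $N$. Kachkovskiy and Safarov \cite{KS} found the correct rate: the distance is at most $C\|[A^*,A]\|^{1/2}$. We are interested in what this rate becomes when the normal matrix must inherit the structure of $A$.

Following Herrera \cite{H1}, a \emph{symmetry map} on a unital $C^*$-algebra is an isometric, unital, $*$-preserving map $\varphi$ which is linear or conjugate-linear, and multiplicative or anti-multiplicative. A relation $\varphi(A)=\zeta A$ with $|\zeta|=1$ is a \emph{phase symmetry} of $A$.

Loring and S{\o}rensen \cite{LS14,LS16} proved Lin's theorem, without a rate, for real, quaternionic, transpose-symmetric and self-dual matrices. Herrera's symmetry bootstrap converts a commuting pair at distance $\varepsilon$ into a symmetric commuting pair at distance $C\sqrt\varepsilon$. From it he obtained Lin's theorem with reflection symmetries and, for invertible $A$, with rotational and dihedral symmetries, when the symmetry maps obey certain commutation relations \cite[Theorems 7.3, 7.4, 8.2]{H1}. Where \cite{KS} can be used as the input, his method gives the exponents $1/4$ and $1/8$, respectively. It gives no rate in the presence of a transpose symmetry. Our first result is the optimal form of these theorems for matrices.

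\begin{thm}\label{main}
There is a universal constant $C$ with the following property. Let $\A$ be a finite dimensional $C^*$-algebra, let $S$ be any set of symmetry maps on $\A$, and let $A\in\A$ have the phase symmetries $\varphi(A)=\zeta_\varphi A$, $\varphi\in S$. Let $\Gamma\subset O(2)$ be generated by the maps $z\mapsto\overline{\zeta_\varphi}z$ for linear $\varphi$ and $z\mapsto\overline{\zeta_\varphi z}$ for conjugate-linear $\varphi$. If $\Gamma$ is finite and contains $n$ rotations, counting the identity, then there is a normal $A'\in\A$ with $\varphi(A')=\zeta_\varphi A'$ for all $\varphi\in S$ and
\[\|A'-A\|\le C\sqrt{n\,\|[A^*,A]\|}.\]
\end{thm}

\begin{remark}
The weighted shifts of \cite[Example 8.5]{H1} show that only $C$ can be improved. For $n\ge2$ let $Ae_k=\dist(k,n\Z)^{1/2}e_{k+1}$, $k\in\Z/n\Z$, so that $\|[A^*,A]\|\le1$. Conjugation by $\operatorname{diag}(e^{2\pi ik/n})$ is a phase symmetry of $A$. A normal matrix with this symmetry is a cyclic shift whose weights have constant modulus, so its distance from $A$ is at least $\frac12\lfloor n/2\rfloor^{1/2}$.

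The ten Altland--Zirnbauer classes in 1D all have $n=1$.
\end{remark}

Three almost commuting self-adjoint matrices need not be nearby commuting ones \cite{Dav}. For real symmetric triples, \cite[Remarks 1.12 and 1.14]{H1} leaves open both whether nearby commuting matrices exist and whether, if they do, they can be chosen real. We answer both questions.

\begin{thm}\label{real}
Let $d\le4$ and let $X_1,\dots,X_d\in M_N(\R)$ be symmetric. There are commuting symmetric $X_1',\dots,X_d'\in M_N(\R)$ with
\[\max_j\|X_j'-X_j\|\le C\max_{i,j}\|[X_i,X_j]\|^{1/2},\]
where $C$ is universal. No such estimate holds for $d=5$.
\end{thm}

To treat triples with symmetries we use the following language. Let $\cH$ be a finite dimensional real Hilbert space. Let $G$ be a closed subgroup of $O(\cH)\times O(d)$ whose image $\Gamma$ in $O(d)$, the \emph{point group}, is finite. The kernel $K$ of $G\to\Gamma$ is the group of \emph{internal symmetries}. For a $d$-tuple $X$ of self-adjoint operators on $\cH$, put $X(v)=\sum v_jX_j$ and
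\[\|X\|=\sup_{|v|=1}\|X(v)\|,\qquad \delta(X)=\sup_{|v|=|w|=1}\|[X(v),X(w)]\|.\]
We call $X$ \emph{covariant} if $gX(v)g^{-1}=X(gv)$ for all $g\in G$, and we write $\dist_G(X)$ for its distance to the commuting covariant tuples. Thus $\dist_K(X)$ is the distance to the commuting self-adjoint tuples in the commutant $\B$ of $K$.

For $d=3$, the \emph{spectral localizer} \cite{L15} at $\lambda\in\R^3$ is the skew-adjoint element
\[L_\lambda=\sum_{j=1}^3(X_j-\lambda_j)\otimes\mathbf e_j\in\B\otimes_\R\HH,\]
where the $\mathbf e_j$ are the quaternion units. Let $\mathcal G_0$ be the connected component of $1\otimes\mathbf e_1$ among the invertible skew-adjoint elements, and set
\[\kappa(X)=\sup_{\lambda\in\R^3}\dist(L_\lambda,\mathcal G_0).\]
For $\B=M_N(\R),M_N(\C),M_N(\HH)$, the algebra $\B\otimes_\R\HH$ is $M_N(\HH)$, $M_{2N}(\C)$, $M_{4N}(\R)$, respectively. In the first case $\mathcal G_0$ is dense in the skew-adjoint matrices, so $\kappa=0$. In the second it is singled out by having signature zero, and in the third by the sign of the Pfaffian. These are Loring's indices.

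\begin{thm}\label{triples}
Every covariant triple $X$ satisfies
\begin{enumerate}[label=(\roman*)]
\item $\dist_K(X)\le\dist_G(X)\le C_\Gamma\dist_K(X)$, where $C_\Gamma$ depends only on $\Gamma$;
\item $\frac13\kappa(X)\le\dist_K(X)\le C\big(\delta(X)^{1/2}+\kappa(X)\big)$, where $C$ is universal.
\end{enumerate}
\end{thm}

Part (i) replaces the exponent $1/4$ of \cite[Corollary 1.11]{H1} by $1$. Earlier results on the sufficiency of the index, such as \cite{L98,GL,HL,LS13}, concern matrices that almost represent a space of dimension two. Part (ii) has no such hypothesis.

\begin{remark}
For two position operators and a Hamiltonian, Theorem \ref{triples} answers the approximation question of \cite{L15} in every 2D symmetry class. Nearby commuting matrices in the same class exist:
\begin{itemize}
\item always, in classes AI, BDI and CI;
\item unless the signature prevents it, in classes A, AIII, D and C;
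\item unless the sign of the Pfaffian prevents it, in classes AII, DIII and CII.
\end{itemize}
Theorem \ref{real} also settles class AI in 3D.
\end{remark}

\begin{corollary}\label{cor}
\begin{enumerate}[label=(\roman*)]
\item Self-adjoint matrices $X,Y$ over $\R$, $\C$ or $\HH$ are within $C\|XY+YX\|^{1/2}$ of anti-commuting self-adjoint matrices of the same kind.
\item Unitary matrices $U,V$ with Bott index zero are within $C\|[U,V]\|^{1/2}$ of commuting unitaries.
\end{enumerate}
\end{corollary}

The best exponents that we know of were $1/8$ in the complex case of (i) \cite{H2} and $2/15$ in (ii) (\cite{DHK}, as quoted in \cite{H2}).

The results above are finite dimensional, and our proofs do not give numerical constants. In an arbitrary von Neumann algebra, Theorem \ref{vN} shows that the bootstrap theorems \cite[Theorems 7.1 and 7.6]{H1} hold with $C\varepsilon$ in place of $C\sqrt\varepsilon$. This also removes the square root from \cite[Theorem 7.3]{H1}.

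\medskip
The paper has three parts. Sections \ref{sym} and \ref{proj} convert an almost commuting tuple into a projection of short range, and characterize nearly commuting tuples in terms of this projection. Section \ref{internal} proves Theorem \ref{real}. There, $K$-theory trivializes the projection after an auxiliary summand is added, and a dimension count shows that the summand can be borrowed from the projection itself. Lin's theorem is not used. Sections \ref{boot}--\ref{index} treat point groups and the localizer.

Several of the ideas have precedents. Adding a commuting summand and then removing it is the scheme of \cite{Dav,GL,KS}. The relation of almost commuting matrices to localized bases is developed in \cite{HL}, and that of localized bases to Roe algebras in \cite{LT}. Bols \cite{Bols} recently argued in the direction opposite to ours, deducing localized bases on $\Z^2$ from Lin's theorem. Ideals defined by local rank bounds appear in \cite{CW}. Building projections over a fundamental domain and transporting them by the symmetries is Herrera's idea \cite{H1}, and we orthogonalize as L\"owdin did \cite{Low}.

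\section{Symmetry Maps and Covariant Tuples}\label{sym}

\begin{prop}\label{translate}
In the setting of Theorem \ref{main} there are $\cH$ and $G$, with point group $\Gamma$, whose covariant pairs are exactly the pairs $(\Re B,\Im B)$ with $B\in\A$ and $\varphi(B)=\zeta_\varphi B$ for all $\varphi\in S$.
\end{prop}
\begin{proof}
Let $\cH=\A$ with inner product $\Re\operatorname{Tr}(a^*b)$, where $\operatorname{Tr}$ is $1$ on minimal projections. Acting by left multiplication, $\A$ is the commutant of the right multiplications by unitaries. Put these in $G$, acting trivially on $\R^2$.

For $\varphi\in S$, one of $\varphi$ and $a\mapsto\varphi(a^*)$ is a real $*$-automorphism $\alpha$. It is orthogonal on $\cH$, and conjugation by it agrees with $\varphi$ on the self-adjoint elements of $\A$. Write $X(v)=\Re(\bar vB)$ for $v\in\C$. Then $\varphi(B)=\zeta_\varphi B$ is equivalent to $\varphi(X(v))=X(\gamma v)$ for all $v$, where $\gamma$ is the generator of $\Gamma$ attached to $\varphi$. Add the pairs $(\alpha,\gamma)$ to $G$ and take the closed group generated.
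\end{proof}

Averaging a commuting tuple destroys commutativity only to second order.

\begin{lemma}\label{average}
If a covariant tuple $X$ is within $\varepsilon$ of a commuting self-adjoint tuple $X'$, then it is within $\varepsilon$ of a covariant tuple $\bar X$ with $\delta(\bar X)\le4\varepsilon^2$.
\end{lemma}
\begin{proof}
Each tuple $X^g(v)=gX'(g^{-1}v)g^{-1}$ commutes and is within $\varepsilon$ of $X$. The Haar average $\bar X=\int X^g\,dg$ is covariant, and
\[[\bar X(v),\bar X(w)]=-\frac12\iint[X^g(v)-X^h(v),\,X^g(w)-X^h(w)]\,dg\,dh.\qedhere\]
\end{proof}

\section{Controlled Projections and Nearly Commuting Operators}\label{proj}

The upper bounds in Theorems \ref{main}, \ref{real} and \ref{triples} are homogeneous. If one of them failed, rescaling would give a sequence of examples for which the right side is bounded and the left side is not. We therefore work with \emph{families}: all spaces, groups and operators depend on a suppressed index $\nu$ in a countable set. The words ``bounded'' and ``constant'', and the letters $C,c,r,k$, always refer to bounds that are uniform in $\nu$.

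\begin{defn}
Let $\Gamma$ act isometrically on a metric space $Z$. A \emph{module} over $Z$ is a finite dimensional orthogonal representation $\M$ of $G$ with an orthogonal decomposition $\M=\bigoplus_{z\in Z}\M_z$ such that $g\M_z=\M_{gz}$. For $\Omega\subset Z$, let $1_\Omega$ be the projection onto $\M_\Omega=\bigoplus_{z\in\Omega}\M_z$.

An operator $T$ between modules has \emph{propagation} at most $r$ if $1_{\{z\}}T1_{\{z'\}}=0$ whenever $\dist(z,z')>r$. A bounded equivariant $T$ is \emph{controlled} if for every $\epsilon>0$ it is within $\epsilon$ of an operator $T^\flat$ of bounded propagation. By averaging we always take $T^\flat$ equivariant, and self-adjoint if $T$ is.

Controlled projections $P,P'$ are \emph{equivalent}, written $P\sim P'$, if $P=W^*W$ and $P'=WW^*$ for a controlled $W$. We call $P$ \emph{trivial} if it is equivalent to the identity $I_\N$ of some module $\N$.
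\end{defn}

Controlled operators are closed under sums, products, adjoints and uniform limits, and so under continuous functional calculus. We will use two facts repeatedly.
\begin{description}
\item[Polar parts.] If $T=TP$ is controlled and $T^*T\ge cP$ with $c>0$, then the polar part of $T$ is controlled, so $P$ is equivalent to the range projection of $T$. In particular, $P$ is equivalent to a subprojection of $P'$ if $\|(1-P')P\|\le c<1$, and $P\sim P'$ if $\|P-P'\|\le c<1$.
\item[Moving points.] An equivariant map $q:Z\to Z'$ makes $\M$ a module $q_*\M$ over $Z'$. If $q$ is uniformly Lipschitz, it preserves control and triviality. Moving the points of a module equivariantly by a bounded distance does not change which operators are controlled.
\end{description}

A module over $\R^d$ is the same thing as a commuting covariant tuple $x$, where $x_j=z_j$ on $\M_z$. We write $[x,T]$ for the tuple $(x_jT-Tx_j)_j$.

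\begin{lemma}\label{smooth}
Let $T$ be an operator between modules over $\R^d$.
\begin{enumerate}[label=(\roman*)]
\item For each $r>0$, $T$ is within $C\|[x,T]\|/r$ of an operator of propagation at most $r$.
\item If $T$ has propagation at most $r$, then $\|[x,T]\|\le Cr\|T\|$.
\end{enumerate}
Moreover:
\begin{enumerate}[label=(\roman*),resume]
\item If $X,Y$ are self-adjoint tuples, $T$ is within $1/2$ of a unitary and $YT-TX$ is bounded, then $YW-WX$ is bounded for the polar part $W$ of $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f(y)=\int h(t)e^{it\cdot y}dt$ be real, smooth and compactly supported. The operator $\int h(t)e^{ix(t)/r}Te^{-ix(t)/r}dt$ is $T$ with its $(z,z')$ block multiplied by $f((z-z')/r)$. For (i), take $f$ supported in the unit ball with $f(0)=1$, and use $\|e^{ix(t)/r}Te^{-ix(t)/r}-T\|\le|t|\|[x,T]\|/r$. For (ii), take $f(y)=y_j$ on the unit ball. In (iii), $[X,T^*T]$ is bounded, and hence so is $[X,(T^*T)^{-1/2}]$ by the binomial series.
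\end{proof}

\begin{defn}
Let $x:Z\to\R^d$ be equivariant and uniformly Lipschitz. A \emph{model} over $Z$ of a covariant tuple $X$ is an equivariant isometry $V$ from $\cH$ into a module over $Z$ such that $xV-VX$ is bounded and $VV^*$ is controlled.
\end{defn}

\begin{lemma}\label{dilate}
If $\delta(X)$ is bounded, then $X$ has a model over $\R^d$.
\end{lemma}
\begin{proof}
Fix a real even $f\in C_c^\infty((-\pi,\pi)^d)$ of $L^2$ norm one. Define an isometry into $L^2(\T^d;\cH_\C)=\ell^2(\Z^d;\cH_\C)$ by $(V\xi)(t)=f(t)e^{iX(t)}\xi$. Its Fourier coefficients $V_m$ are real because $f$ is even, and they commute with $K$. The operator $x(v)$ is $-i\partial_v$, and Duhamel's formula gives
\[\|-i\partial_ve^{iX(t)}-e^{iX(t)}X(v)\|\le|t||v|\delta(X).\]
So $xV-VX$ is bounded. Since $\dim\cH<\infty$, restricting $m$ to a large finite set $F$ and taking the polar part changes $V$ and $xV$ arbitrarily little. Assume this has been done.

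Now let $\M=\ell^2(\Gamma\times F)\otimes\cH$, with the summand $(\gamma,m)$ placed at $\gamma m$ and with $g(e_{\gamma,m}\otimes\xi)=e_{g\gamma,m}\otimes g\xi$. Replace $V$ by the map with components $|\Gamma|^{-1/2}g_\gamma V_mg_\gamma^{-1}$, where $g_\gamma\in G$ is any lift of $\gamma$. This is an equivariant isometry with the same bound on $xV-VX$. Hence $[x,VV^*]$ is bounded, and $VV^*$ is controlled by Lemma \ref{smooth}(i).
\end{proof}

The next lemma is our projection characterization. It loses only a constant factor.

\begin{lemma}\label{char}
Let $V$ be a model of $X$ over $Z$. If $VV^*$ is trivial, then $\dist_G(X)$ is bounded. The converse holds when $Z=\R^d$.
\end{lemma}
\begin{proof}
Let $W$ be a controlled isometry from a module onto the range of $V$, and take $W^\flat$ within $1/2$ of it. Then $T=V^*W^\flat$ is within $1/2$ of a unitary, and
\[XT-Tx=(XV^*-V^*x)W^\flat+V^*[x,W^\flat]\]
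is bounded. By Lemma \ref{smooth}(iii), the polar part of $T$ carries $x$ to a commuting covariant tuple at bounded distance from $X$. Conversely, such a tuple makes $\cH$ a module for which $[x,V]$ is bounded, so $V$ is controlled.
\end{proof}

\section{Lin's Theorem with Internal Symmetries}\label{internal}

In this section $G=K$ acts trivially on $\R^d$.

\begin{thm}\label{trivial}
A controlled projection on a module over $\R^d$ is trivial if $d\le2$. It is also trivial if $d\le4$ and $K=\{1\}$.
\end{thm}

Decompose the module into isotypic components and pass to multiplicity spaces, enlarging the index set. By Schur's lemma, we may then assume that modules are Hilbert spaces over a fixed $\F\in\{\R,\C,\HH\}$, that operators are $\F$-linear, and that there is no group. The next three lemmas hold for every $d$. Distances in $\R^d$ are measured in the sup norm, and $B(a,r)$ denotes a closed ball.

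Write $\M\prec\N$ if there is a constant $k$ such that $\dim\M_\Omega\le k\dim\N_{\Omega+B(0,k)}$ for all $\Omega\subset\R^d$. We first show that a fixed proportion of any projection is trivial, locally everywhere.

\begin{lemma}\label{reservoir}
For every controlled projection $P$ there are modules $\M\prec\N$ supported on $\Z^d$ such that $P$ is equivalent to a projection on $\M$, and $P\sim P_1\oplus I_\N$ for some controlled projection $P_1$.
\end{lemma}
\begin{proof}
Let $\theta=3^{-d}/8$. Choose $P^\flat$ within $\theta/4$ of $P$, with propagation at most an integer $r$. Tile $\R^d$ by half-open cubes $Q$ of side $r$ centered on $r\Z^d$, and move each point to the center of its cube. Then $P^\flat$ connects only cubes that coincide or touch.

Let $\Pi_Q$ be the spectral projection of $1_QP1_Q$ for $(\theta,1]$. Let $\Pi=\sum\Pi_Q$, and let $\M$ be its range. Since $\|P(1-\Pi)1_Q\|^2\le\theta$, every block of $(1-\Pi)P(1-\Pi)$ has norm at most $\theta$. Comparing with $P^\flat$, which has at most $3^d$ nonzero block diagonals, we get
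\[\|(1-\Pi)P(1-\Pi)\|\le3^d(\theta+\theta/4)+\theta/4<1/2.\]
So $P$ is equivalent to a projection on $\M$.

Go through the cubes with $\Pi_Q\ne0$ in order of decreasing rank, keeping a cube if it touches none that was kept earlier. Let $\Sigma$ be the sum of $\Pi_Q$ over the kept cubes, and let $\N$ be its range. Every discarded cube touches a kept cube of at least the same rank, so $\M\prec\N$. The operator $\Sigma P^\flat\Sigma$ is block diagonal, and so is at least $\frac34\theta\Sigma$. Hence $\Sigma P\Sigma\ge\frac12\theta\Sigma$, and the polar part of $P\Sigma$ makes $I_\N$ equivalent to a subprojection of $P$.
\end{proof}

The constant in $\M\prec\N$ may be very large. The following cancellation lemma shows that its size does not matter.

\begin{lemma}\label{cancel}
If $P_1\oplus I_\M$ is trivial and $\M\prec\N$, then $P_1\oplus I_\N$ is trivial.
\end{lemma}
\begin{proof}
There is a controlled isometry $V:\M\to\M'$ with $1-VV^*\sim P_1$. Choose $V^\flat$ within $1/10$ of $V$, with propagation at most $r\ge1$. Let $k$ be an integer constant for $\M\prec\N$, and put $m=49^dk$ and $L=3rm$. For each $a\in L\Z^d$, one of the $m$ disjoint shells
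\[\{z:L+3rj\le|z-a|<L+3r(j+1)\},\qquad0\le j<m,\]
which we call $\Omega_a$, satisfies
\begin{equation}\label{shell}
\dim\M_{\Omega_a}\le\frac1m\dim\M_{B(a,2L)}\le49^{-d}\dim\N_{B(a,3L)}.
\end{equation}
Let $\Omega=\bigcup\Omega_a$.

We first cancel the part of $\M$ outside $\Omega$. Put two points of $\Omega^c$ in the same class if they lie on the same side of every $\Omega_a$. Every point is enclosed by some shell, so the classes have diameter at most $4L$. Distinct classes are at least $3r$ apart, so their $r$-neighborhoods are disjoint. In $\M'$, move each of these neighborhoods to one of its points. The projection $E$ onto $V^\flat\M_{\Omega^c}$ now has propagation zero, so $1-E$ is the identity of a module. Since $\|E-V1_{\Omega^c}V^*\|\le1/2$,
\[1-E\sim(1-VV^*)+V1_\Omega V^*\sim P_1\oplus I_{\M_\Omega}.\]
Thus $P_1\oplus I_{\M_\Omega}$ is trivial.

It remains to find $\M_\Omega$ inside $\N$. Tile $\R^d$ by half-open cubes of side $L$ centered on $L\Z^d$. Among the $7^d$ cubes covering $B(a,3L)$, let $Q(a)$ maximize $\dim\N_Q$. By \eqref{shell}, $\dim\M_{\Omega_a}\le7^{-d}\dim\N_{Q(a)}$. Each cube equals $Q(a)$ for at most $7^d$ points $a$. So a basis of $\M_\Omega$ can be matched with part of a basis of $\N$, moving each vector a bounded distance. Hence $I_\N\sim I_{\M_\Omega}\oplus I_{\N'}$ for some module $\N'$, and the lemma follows.
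\end{proof}

We now build an algebra whose $K$-theory allows only those stabilizations that Lemma \ref{cancel} can remove. Given $P$, take $\N$ from Lemma \ref{reservoir}. For $a\in\Z^d$ put $n_k(\nu,a)=k\dim\N_{B(a,k)}$, and define real $C^*$-algebras
\[D_k=\prod_{\nu,a}M_{n_k(\nu,a)}(\F),\qquad D=\overline{\bigcup_kD_k},\qquad\cR=D\rtimes\Z^d.\]
The inclusions $D_k\subset D_{k+1}$ are as upper left corners, and $\Z^d$ acts by translating $a$. A unit translation maps $D_k$ into $D_{k+1}$. The units $e_k$ of the $D_k$ form an approximate unit for $\cR$.

We let $\cR$ act on the family of spaces $\ell^2(\Z^d\times\mathbb N;\F)$. This action is faithful, because $\Z^d$ is amenable and the canonical conditional expectation onto $D$ is given by taking the diagonal part. Then $e_k\cR e_k$ is the algebra of controlled operators on the range of $e_k$. That range is a module $\prec\N$, and every module $\M\prec\N$ on $\Z^d$ embeds in it for some $k$. So, after replacing $P$ by an equivalent projection, we have $P\in\cR$.

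\begin{lemma}\label{criterion}
If $[P]$ lies in the image of $KO_0(D)\to KO_0(\cR)$, then $P$ is trivial.
\end{lemma}
\begin{proof}
By continuity of $K$-theory, $[P]=[p]-[q]$ in $KO_0(e_k\cR e_k)$ for some $k$ and some projections $p,q$ in matrices over $D_k$. So $P\oplus q\oplus e_k^{\oplus j}\sim p\oplus e_k^{\oplus j}$ for some $j$. Each of $p,q,e_k$ is the identity of a module $\prec\N$. Since $P\sim P_1\oplus I_\N$, it follows that $P_1\oplus I_\M$ is trivial for some $\M\prec\N$. Now apply Lemma \ref{cancel}.
\end{proof}

We use two standard exact sequences for a real $C^*$-algebra $B$; see \cite{Sch}, and also \cite{Boe} for the first. They are the sequence relating real and complex $K$-theory, and the Pimsner--Voiculescu sequence:
\begin{gather}
K_{j+2}(B_\C)\to KO_j(B)\to KO_{j+1}(B)\xrightarrow{\,c\,}K_{j+1}(B_\C)\to KO_{j-1}(B),\label{wood}\\
KO_j(B)\to KO_j(B\rtimes_\alpha\Z)\to KO_{j-1}(B)\xrightarrow{1-\alpha_*}KO_{j-1}(B).\label{PV}
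\end{gather}
Here $c$ is complexification. Separability is not needed, since $K$-theory commutes with inductive limits.

\begin{lemma}\label{KD}
We have $KO_{-1}(D)=0$, and if $\F=\R$ also $KO_{-2}(D)=KO_{-3}(D)=0$. A nonzero translation fixes no nonzero element of $KO_{-2}(D)$, nor of $KO_{-4}(D)$ if $\F=\R$.
\end{lemma}
\begin{proof}
Projections over $D_k$ are classified by their ranks. So $KO_0(D)$ is the group $\Lambda$ of integer-valued functions $f(\nu,a)$ with $|f|\le n_k$ for some $k$. Likewise, for $\F=\R,\C,\HH$, the map $c$ in degree zero is the identity of $\Lambda$, the diagonal $\Lambda\to\Lambda^2$, and multiplication by $2$ on $\Lambda$. It is injective in each case. The odd $K$-groups of $D_\C$ vanish, since each $(D_k)_\C$ is a von Neumann algebra.

It follows from \eqref{wood} that $KO_{-1}(D)=0$, that $KO_{-2}(D)=\operatorname{coker}c$ is $0$, $\Lambda$ or $\Lambda/2\Lambda$, and that $KO_{-3}(D)$ embeds in $KO_{-2}(D)$. For $\F=\R$ we also have $KO_{-4}(D)=KO_0(D\otimes\HH)=\Lambda$. These identifications commute with translations. Elements of $\Lambda$ and $\Lambda/2\Lambda$ are functions, with values in $\Z$ or $\Z/2\Z$, that have finite support in $a$ for each $\nu$. Such a function is fixed by a nonzero translation only if it vanishes.
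\end{proof}

\begin{proof}[Proof of Theorem \ref{trivial}]
In the cases considered, Lemma \ref{KD} says that $KO_{-j}(D)=0$ for $1\le j<d$, and that $1-\alpha_*$ is injective on $KO_{-d}(D)$ for a unit translation $\alpha$. Let $B_i=D\rtimes\Z^i$. By \eqref{PV} and induction on $i=1,\dots,d$, the map $KO_0(B_{i-1})\to KO_0(B_i)$ is onto and $KO_{-j}(B_i)=0$ for $1\le j\le d-i$. So $KO_0(D)\to KO_0(\cR)$ is onto, and Lemma \ref{criterion} applies.
\end{proof}

The estimate in Theorem \ref{real} now follows from Lemma \ref{dilate}, Theorem \ref{trivial} and Lemma \ref{char}. Its failure for $d=5$ is an obstruction of the kind studied in \cite{BLR}. For completeness, we check it on the fuzzy four-sphere.

\begin{example}
Let $c_1,\dots,c_5\in M_2(\HH)\subset M_4(\C)$ be anti-commuting self-adjoint unitaries. On $\operatorname{Sym}^m\C^4$, let $X_j$ be the average of $c_j$ over the $m$ tensor factors. Then $\|[X_i,X_j]\|\le2/m$. For even $m$, the $m$th tensor power of the quaternionic structure is a real structure, in which the $X_j$ are real symmetric.

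On $\C^4\otimes\C^4$ we have $\sum c_j\otimes c_j=2s-1+8p$, where $s$ is the flip and $p$ projects onto the invariant symplectic tensor. Consequently $\sum X_j\otimes c_j$ equals $1$ on $\operatorname{Sym}^{m+1}\C^4$, equals $1+4/m$ on the copy of $\operatorname{Sym}^{m-1}\C^4$, and equals $-1-2/m$ on the rest. Its signature is $2(m+2)$. For a commuting tuple the corresponding matrix has symmetric spectrum. So every commuting self-adjoint tuple $X'$ has $\max_j\|X_j'-X_j\|\ge1/5$.
\end{example}

\section{A Symmetry Bootstrap without Loss}\label{boot}

Let $\Gamma$ act on a finite simplicial complex with vertex set $\mathcal V$, in such a way that a simplex mapped to itself has all its vertices fixed. The \emph{cone} on the complex is
\[Z=\{z\in[0,\infty)^{\mathcal V}:\text{the support of $z$ is a simplex or is empty}\},\]
with the sup metric. Let $Z_j$ consist of the points with at most $j$ nonzero coordinates. For a simplex $\sigma$ with $j$ vertices, let $q_\sigma:Z\to\R^j$ be the coordinate projection. It is $1$-Lipschitz and invariant under the stabilizer $G_\sigma$. The complex may vary with $\nu$, and we assume no bound on its size.

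\begin{lemma}\label{peel}
Let $P$ be a controlled projection over $Z_j$, $j\ge1$. Suppose that the family of projections $(q_\sigma)_*P$, indexed by $\nu$ and the simplices $\sigma$ with $j$ vertices, is trivial for the groups $G_\sigma$. Then $P\sim P_0\oplus I_\N$ for a module $\N$ and a controlled projection $P_0$ over $Z_{j-1}$.
\end{lemma}
\begin{proof}
Let $P$ act on $\M$, and fix a small absolute constant $\epsilon$. For one $\sigma$ in each orbit, take a $G_\sigma$-equivariant controlled isometry $W_\sigma:\N^\sigma\to(q_\sigma)_*\M$ with range projection $P$. Choose $W^\flat_\sigma$ and $P^\flat$ within $\epsilon$ of $W_\sigma$ and $P$, all of propagation at most $r$. Transport these data to the other simplices by inducing from $G_\sigma$ to $G$.

Put $O_t=(t,\infty)^j$ and $\Omega_{\sigma,t}=Z_j\cap q_\sigma^{-1}(O_t)$. The sets $\Omega_{\sigma,0}$ are pairwise disjoint, and $q_\sigma$ maps $\Omega_{\sigma,0}$ isometrically onto $O_0$. So $\N=\bigoplus_\sigma\N^\sigma_{O_{2r}}$ is a module over $Z_j$. The $W_\sigma^\flat$ restrict to an equivariant operator $T:\N\to\M$ of propagation at most $r$, whose $\sigma$-summand has range in $\M_{\Omega_{\sigma,r}}$.

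Let $\Omega=\bigcup_\sigma\Omega_{\sigma,3r}$. By disjointness, each of the operators
\[T^*T-1,\qquad P^\flat T-T,\qquad(P^\flat-TT^*)1_\Omega\]
is an orthogonal direct sum over $\sigma$. The summands are compressions of $W_\sigma^{\flat*}W_\sigma^\flat-1$, of $P^\flat W^\flat_\sigma-W^\flat_\sigma$ and of $P^\flat-W^\flat_\sigma W_\sigma^{\flat*}$, respectively. For the last of these, note that $W_\sigma^{\flat*}$ maps $\M_{\Omega_{\sigma,3r}}$ into $\N^\sigma_{O_{2r}}$. All three operators therefore have norm $O(\epsilon)$, however many simplices there are.

Hence the polar part $V$ of $PT$ is a controlled isometry within $O(\epsilon)$ of $T$, and the projection $P-VV^*$ satisfies $\|(P-VV^*)1_\Omega\|\le1/2$. It is thus equivalent to a projection on $\M_{\Omega^c}$. The equivariant map $z\mapsto(\max(z_v-3r,0))_v$ moves $Z_j\setminus\Omega$ into $Z_{j-1}$ by a bounded distance.
\end{proof}

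\begin{corollary}\label{cones}
Every controlled projection over $Z_2$ is trivial.
\end{corollary}
\begin{proof}
By Theorem \ref{trivial}, Lemma \ref{peel} applies with $j=2$ and then with $j=1$. Over the single point $Z_0$, the range of any invariant projection is a module.
\end{proof}

\begin{proof}[Proof of Theorem \ref{triples}(i)]
The first inequality is clear. For the second, fix $\Gamma$ and take a family with $\dist_K(X)$ bounded. By Lemma \ref{average} we may assume that $\delta(X)$ is bounded too. Let $V$ be a model over $\R^3$. By Lemma \ref{char}, $P=VV^*$ is trivial for the group $K$.

Take a $\Gamma$-invariant convex polytope with $0$ in its interior, and let $Z$ be the cone on the barycentric subdivision of its boundary. The map $z\mapsto\sum z_vv$ is an equivariant bi-Lipschitz identification of $Z=Z_3$ with $\R^3$. The stabilizer of each triangle is $K$, so Lemma \ref{peel} applies with $j=3$. By Corollary \ref{cones}, $P$ is trivial for $G$. Lemma \ref{char} now shows that $\dist_G(X)$ is bounded.
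\end{proof}

When the symmetries act faithfully on the spectrum of a single operator, no $K$-theory is needed and the bootstrap works in any von Neumann algebra. Families are not used in the rest of this section.

\begin{thm}\label{vN}
Let $\A$ be a von Neumann algebra and $U,B\in\A$, with $U$ self-adjoint or unitary. Let $Z$ be $\R$ or $\T$ accordingly. Let $\Gamma$ be a finite group of symmetry maps such that each $\varphi\in\Gamma$ satisfies $\varphi(U)=\zeta_\varphi U$ and sends $B$ to a unimodular multiple of $B$ or $B^*$. Assume that the maps $z\mapsto\overline{\zeta_\varphi}\varphi(zI)$ are distinct transformations of $Z$. Let $S$ be a set of weakly continuous linear symmetry maps commuting with $\Gamma$.

Suppose that $U',B'\in\A$ commute, that $U'$ has the same type as $U$ and is fixed by $S$, and that $\|U'-U\|,\|B'-B\|\le\varepsilon$. In the unitary case, suppose that $\varepsilon$ is small in terms of $|\Gamma|$.

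Then there is $U''$ of the same type, fixed by $S$, with $\varphi(U'')=\zeta_\varphi U''$ for $\varphi\in\Gamma$ and with a finite spectral decomposition $\sum zF_z$ when $\varepsilon>0$, such that $B''=\sum F_zBF_z$ satisfies
\[\|U''-U\|,\ \|B''-B\|\le C\varepsilon.\]
The constant depends only on $|\Gamma|$. The map $B\mapsto B''$ is unital and completely positive, and commutes with $S\cup\Gamma$.
\end{thm}
\begin{proof}
We may assume that $\varepsilon>0$ and $U\ne0$. Write $\approx$ for equality up to $C\varepsilon$. Replace $U'$ by a Borel function $\sum ze_z$ of itself which has finite spectrum in $Z$ and is within $\varepsilon$ of $U'$. The $e_z$ commute with $B'$ and are fixed by $S$. If $\Gamma$ is trivial, this operator serves as $U''$.

The formula $\varphi\cdot Y=\overline{\zeta_\varphi}\varphi(Y)$ defines an isometric action of $\Gamma$ on $\A$ that fixes $U$. Put $U_\varphi=\varphi\cdot U'=\sum(\varphi\cdot z)\varphi(e_z)$. Then $U_\varphi\approx U$, and the $\varphi(e_z)$ commute with some $B_\varphi\approx B$, namely a multiple of $\varphi(B')$ or of its adjoint.

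Choose a finite invariant set $J\subset Z$ such that $\Gamma$ permutes the components of $Z\setminus J$ simply transitively. This is $\{0\}$ on the line, and $|\Gamma|$ equally spaced points on the circle. Let $\Omega$ consist of the points of one component at distance more than $L\varepsilon$ from $J$, and put $E_\varphi=\sum_{z\in\Omega}\varphi(e_z)$.

Spectral projections $E,E'$ of normal operators $Y,Y'$, for sets at distance $t$, satisfy $\|EE'\|\le c\|Y-Y'\|/t$ with $c$ universal \cite{BDM}. Hence $\|E_\varphi E_\psi\|\le4c/L$ for $\varphi\ne\psi$. Take $L=8c|\Gamma|$. The row $R=(E_\varphi)_\varphi$, defined on the direct sum of the ranges of the $E_\varphi$, then has $\|R^*R-1\|\le1/2$. So $T=RR^*=\sum E_\varphi$ has spectrum in $\{0\}\cup[\frac12,\frac32]$. Let $p$ be its support and $h=T^{-1/2}p$. As $hR$ is an isometry, the operators $h\varphi(e_z)h$, for $\varphi\in\Gamma$ and $z\in\Omega$, are orthogonal projections with sum $p$. We have $[E_\varphi,U]\approx0$ and $[E_\varphi,B]\approx0$. The same holds for $h$ and $p$, which are fixed smooth functions of $T$.

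Let $Y$ be the compression to $1-p$ of the average of the $U_\varphi$. Let $U_0$ be $Y$ in the self-adjoint case, and the unitary part of $Y$ in $(1-p)\A(1-p)$ in the unitary case. Then $U_0\approx U(1-p)$. If $z$ is in the spectrum of $U_0$ in this corner, there is a unit vector $\xi$ with $(U_\varphi-z)\xi\approx0$ and $E_\varphi\xi=0$ for all $\varphi$. So $z$ is within $C\varepsilon$ of $Z\setminus\varphi\cdot\Omega$ for every $\varphi$, and therefore within $C\varepsilon$ of $J$.

For $w\in J$, let $p_w\le1-p$ be the spectral projection of $U_0$ for the cluster near $w$. Then $[p_w,B]\approx0$. On the line this holds because $p_0=1-p$. On the circle it holds because $\|U_\varphi\|=1$ gives $[U_0,B]\approx0$, and the clusters are separated by a constant. Define
\[U''=\sum_\varphi hU_\varphi E_\varphi h+\sum_wwp_w,\qquad B_0=\sum_\varphi hB_\varphi E_\varphi h+\sum_wp_wBp_w.\]
Then $U''\approx hUTh+U(1-p)\approx U$, and similarly $B_0\approx B$. The spectral projections $F_z$ of $U''$ are the $h\varphi(e_z)h$ and the $p_w$. They commute with $B_0$, so $\|B''-B\|\le2\|B_0-B\|$.

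Symmetry maps respect products $aba$, functional calculus and unitary parts \cite[Section 2 and Lemma 8.1]{H1}. So $S$ fixes each $F_z$, and $\varphi(F_z)=F_{\varphi\cdot z}$ for $\varphi\in\Gamma$. This gives the remaining assertions.
\end{proof}

\section{Rotations and Reflections of the Plane}\label{rot}

By Proposition \ref{translate}, Theorem \ref{main} follows from the next result.

\begin{thm}\label{pairs}
If $d=2$ and $\Gamma$ contains $n$ rotations, then $\dist_G(X)\le C\sqrt{n\,\delta(X)}$ for every covariant pair $X$.
\end{thm}

Lemma \ref{dilate} and Corollary \ref{cones} already give this with a constant depending on $n$. To get the sharp dependence, we stretch the angular direction by the factor $n$, so that a fundamental domain has the same shape for every $n$.

\begin{proof}
Let $A=X_1+iX_2$, acting on $\cH_\C$. Take a family, with $n$ varying, in which $\|[A^*,A]\|\le1/n$. We must show that $\dist_G(X)$ is bounded. After rotating coordinates, $\Gamma$ lies in the group generated by $z\mapsto e^{2\pi i/n}z$ and $z\mapsto\bar z$. This group acts on the cycle of $4n$th roots of unity without flipping an edge. Let $Z$ be the cone on this cycle. By Corollary \ref{cones} and Lemma \ref{char}, it suffices to construct a model over $Z$.

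Define an equivariant bijection $x:Z\to\C$ by sending the point $(s\cos\alpha,s\sin\alpha)$ of the $j$th quadrant to $se^{i(j\pi/2+\alpha)/n}$. It is uniformly Lipschitz on each quadrant. It is therefore uniformly Lipschitz on $Z$, as one sees by passing from $z$ to $z'$ through their coordinatewise minimum. In the other direction, following an arc and then a ray shows that
\begin{equation}\label{metric}
\dist_Z(su,s'u')\le C\big(|s-s'|+n\min(s,s')|u-u'|\big)\qquad(s,s'\ge0,\ u,u'\in\T).
\end{equation}

\emph{Invertible $A$.} Here we allow $\|[A^*,A]\|\le2/n$. Write $A=|A^*|U$. Taking the unitary part commutes with adjoints, phases, complex conjugation and conjugation by $G$. So $(\Re U,\Im U)$ is a commuting covariant pair on $\cH$. The operator $R=(X_1^2+X_2^2)^{1/2}$ commutes with $G$. From $R^2=\frac12(A^*A+AA^*)$ and $UA^*AU^*=AA^*$ we get
\[\|[U,R^2]\|\le2/n,\qquad\|R-|A^*|\|\le\|R^2-AA^*\|^{1/2}\le1.\]

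Take $0\le\rho\in C_c^\infty(-1,1)$ with $\sum_{m\in\Z}\rho(t-m)^2=1$, and put $\rho_m=\rho(R-m)$ for $m\ge0$. As a function of $R^2$, $\rho_m$ is a smooth bump at scale $m+1$. So is $\rho_mw_m/m$ for $m\ge1$, where $w_m=R^2-m^2+im$. The inequality $\|[U,f(R^2)]\|\le C\|[U,R^2]\|\int|t\hat f(t)|\,dt$ therefore gives
\begin{equation}\label{bumps}
\|[U,\rho_m]\|\le\frac C{n(m+1)},\qquad\|[U,\rho_m]w_m\|=\|[U,\rho_mw_m]-\rho_m[U,R^2]\|\le C.
\end{equation}

Let $\M$ be the sum of one copy of $\cH$ for each $m$ with $\rho_m\ne0$. Make the $m$th copy a module over $Z=\C$ by the spectral decomposition of $mU$. Then $V\xi=(\rho_m\xi)_m$ is an equivariant isometry.

The matrix $VV^*=(\rho_m\rho_{m'})$ is tridiagonal. By \eqref{bumps} and Lemma \ref{smooth}(i), each entry is within $C/r$ of an operator of propagation at most $r/(n(m+1))$ with respect to $U$. By \eqref{metric}, $VV^*$ is then within $3C/r$ of an operator of propagation at most $C(1+r)$ over $Z$. So $VV^*$ is controlled.

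The $m$th component of $(x_1+ix_2)V-VA$ is
\[m[U,\rho_m]+\rho_m(m-R)U+\rho_m(R-|A^*|)U.\]
The second and third terms form columns of norm at most one. For the first, \eqref{bumps} gives
\[\sum_{m\ge1}m^2[U,\rho_m]^*[U,\rho_m]\le C\sum_{m\ge1}m^2|w_m|^{-2}\le C\sum_{m\ge1}\big(1+(R-m)^2\big)^{-1}\le C.\]
Since $x_jV-VX_j$ is a real operator for $j=1,2$, both are bounded. Thus $V$ is a model.

\emph{General $A$.} Let $F$ be the set of $4n$th roots of unity. Identify $\cH$ with the constant functions in $\hat\cH=\cH\otimes\R^F$, and let $e$ project onto $\hat\cH\ominus\cH$. The operator $N=1\otimes\operatorname{diag}(\zeta)_{\zeta\in F}$ is invertible and comes from a covariant pair. So for small enough $t\in(0,1)$, the previous case applies to $\hat A=(A\oplus0)+tN$ and gives a model $\hat V$.

Let $V=\hat V|_\cH$. Then $xV-VX$ is bounded, and so is $x\hat Ve$. The latter shows that $\hat Ve\hat V^*$ is within $C/r$ of its compression to $\{|x|\le r\}$, a subset of $Z$ of diameter at most $r$. Hence $VV^*=\hat V\hat V^*-\hat Ve\hat V^*$ is controlled.
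\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}(i)]
Let $\sigma_1,\sigma_3$ be the real Pauli matrices. The pair $(X\otimes\sigma_1,Y\otimes\sigma_3)$ has commutator of norm $\|XY+YX\|$. It is covariant for the group generated by the unit scalars of $\F$ and by $1\otimes\sigma_1$, $1\otimes\sigma_3$, where the last two act on $\R^2$ as the coordinate reflections. Every covariant pair has the form $(X'\otimes\sigma_1,Y'\otimes\sigma_3)$, and it commutes exactly when $X',Y'$ anti-commute. Apply Theorem \ref{pairs} with $n=2$.
\end{proof}

\section{The Obstruction for Three Matrices}\label{index}

We now prove Theorem \ref{triples}(ii). For a commuting triple, $L_\lambda$ is invertible off the joint spectrum. That set is finite, and $L_\lambda\in\mathcal G_0$ for large $\lambda$, so every $L_\lambda$ lies in the closure of $\mathcal G_0$. This gives $\kappa(X)\le3\dist_K(X)$.

For the upper bound we may treat each simple summand $M_N(\F)$ of $\B$ separately. Take a family with $\delta(X)$ and $\kappa(X)$ bounded, and a model $V$ over $\R^3$. Form $D$ and $\cR$ as in Section \ref{internal}, and let $P\in e_k\cR e_k$ be equivalent to $VV^*$. By Lemmas \ref{criterion} and \ref{char}, it suffices to show that $[P]$ comes from $KO_0(D)$.

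Replace $P$ by the nearby spectral projection of some $P^\flat$. A contour integral then shows that the $[x_j,P]$ are controlled. If $W$ implements $VV^*\sim P$, then Lemma \ref{smooth}(iii), applied to $PW^\flat V$, shows that $X$ is unitarily equivalent to a bounded perturbation of $PxP$. So we may assume that $X=PxP$ on the range of $P$, and $\kappa(X)$ is still bounded.

Let $\Cl$ be the graded real Clifford algebra on anti-commuting odd self-adjoint unitaries $c_1,c_2,c_3$. Its even part is $\HH$, with $\mathbf e_j=-c_1c_2c_3c_j$. Multiplication by the central element $-c_1c_2c_3$ identifies the odd self-adjoint elements of $\B\otimes\Cl$ with the skew-adjoint elements of $\B\otimes\HH$. Under this identification,
\[L_\lambda=P\mathcal D_\lambda P,\qquad\mathcal D_\lambda=\sum_j(x_j-\lambda_j)\otimes c_j.\]
Tile $\R^3$ by unit cubes centered on $\Z^3$. The hypothesis on $\kappa$ is used to open a gap in $L_\lambda$ along the edges of this tiling.

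\begin{lemma}\label{lowenergy}
Given $b,g>0$, the following holds for all large $r$. Let $L,R,R'$ be self-adjoint with $\|R\|,\|R'\|\le b$ and $|L+R|\ge g$. Let $F$ be the spectral projection of $L$ for $[-r,r]$. If $FR'F=FRF$, then $|L+R'|\ge g/2$.
\end{lemma}
\begin{proof}
Suppose that $\|(L+R')\xi\|<g/2$ for a unit vector $\xi$. Then $\|L\xi\|\le b+g$, so $\|(1-F)\xi\|=O(1/r)$ and $\|F(L+R)\xi\|\le g/2+O(1/r)$. The vector $\eta=\xi-L^{-1}(1-F)(L+R)\xi$ satisfies $\eta=\xi+O(1/r)$ and $(L+R)\eta=F(L+R)\xi+O(1/r)$. For large $r$ this contradicts $|L+R|\ge g$.
\end{proof}

\begin{lemma}\label{edges}
On the $1$-skeleton there is a bounded, uniformly continuous family of odd self-adjoint operators $R_\lambda=PR_\lambda P$ such that $\mathcal D_\lambda R_\lambda$ is bounded and $|L_\lambda+R_\lambda|\ge c>0$ on the range of $P$.
\end{lemma}
\begin{proof}
At each vertex $a$, take an element of $\mathcal G_0$ at bounded distance from $L_a$ and push its spectrum out of $(-1,1)$. This gives $S_a\in\mathcal G_0$ with $|S_a|\ge1$ and $S_a-L_a$ bounded.

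Let $a,a'$ be the ends of an edge. Then $S_a$ and $S_{a'}$ are bounded perturbations of $L=L_a$. Take $F$ from Lemma \ref{lowenergy}; it is even. By that lemma, the segments from $S_a$ and $S_{a'}$ to
\[(1-F)L\oplus FS_aF\qquad\text{and}\qquad(1-F)L\oplus FS_{a'}F\]
have gap at least $1/2$. The two $F$-corners are bounded. As skew-adjoint matrices they have the same signature if $\F=\C$, and the same Pfaffian sign if $\F=\HH$, since both direct sums lie in $\mathcal G_0$. Deform the corners linearly to their polar parts. These are conjugate by an element of a group $Sp(m)$, $U(m)$ or $SO(m)$, which can be written $e^Y$ with $\|Y\|\le\pi$. Altogether we get a path from $S_a$ to $S_{a'}$ that has bounded speed and gap at least $1/2$, and stays at bounded distance from $L$.

This defines $S_\lambda$ on the $1$-skeleton. Let $f:\R\to[0,1]$ be even, smooth, compactly supported and equal to $1$ on a large interval. Put $R_\lambda=f(L_\lambda)(S_\lambda-L_\lambda)f(L_\lambda)$. Lemma \ref{lowenergy} gives $|L_\lambda+R_\lambda|\ge1/4$. Finally, $\mathcal D_\lambda R_\lambda=L_\lambda R_\lambda+[\mathcal D_\lambda,P]R_\lambda$ is bounded.
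\end{proof}

For a real $C^*$-algebra $B$, write $h(B)=KKO(\R,B\otimes\Cl)=KO_{-3}(B)$. We use Kasparov's equivariant Bott periodicity \cite[\S\S4--5]{Kas}: Clifford multiplication by $y\in\R^3$ defines an invertible element of $KKO^{\Z^3}(\R,C_0(\R^3)\otimes\Cl)$, where $\Z^3$ acts by translations. Tensoring with $D$ and applying descent \cite[\S3]{Kas} gives an isomorphism
\[\beta:KO_0(\cR)\to h(\cT),\qquad\cT=C_0(\R^3,D)\rtimes\Z^3.\]
As before, one passes to the limit over separable invariant subalgebras of $D$.

\begin{proof}[Proof of the upper bound in Theorem \ref{triples}(ii)]
We first make $\cT$ concrete. At $\lambda\in\R^3$, let $f\in C_0(\R^3,D)$ act as the diagonal operator whose entry at $a\in\Z^3$ is the $a$-component of $f(a-\lambda)$, and let $\Z^3$ act by shifts. This is faithful for the same reason as for $\cR$. It identifies $\cT$ with the closure of the bounded, uniformly continuous functions $T:\R^3\to\cR$ for which, for some $k$, each $T(\lambda)$ lives on the range of $e_k1_{B(\lambda,k)}$.

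In this picture, Clifford multiplication becomes $\mathcal D_\lambda$. Since $[x_j,P]\in\cR$, the usual formula for pairing a projection with an unbounded cycle shows that $\beta[P]$ is represented by the operator $\lambda\mapsto L_\lambda$ on the Hilbert module $P\cT\otimes\Cl$.

Let $\cT_j$ be the quotient of $\cT$ obtained by restricting $\lambda$ to the $j$-skeleton. For fixed $s$, the families $(T(a+s))_{a\in\Z^3}$, with the $a$th term translated by $-a$, form the algebra $D\otimes\mathcal K(\ell^2\Z^3)$. So $\cT$ is the mapping torus of a $\Z^3$-action on $D\otimes\mathcal K$. The kernel $\mathcal I_j$ of $\cT_j\to\cT_{j-1}$ is a sum of $\binom3j$ copies of $C_0(\R^j,D\otimes\mathcal K)$. In particular, by Lemma \ref{KD},
\[h(\mathcal I_2)=KO_{-1}(D)^3=0,\qquad h(\mathcal I_3)=KO_0(D).\]

The image of $h(\mathcal I_3)$ in $h(\cT)$ is generated by the classes $\beta[p]$, where $p$ is a projection over $D$. Indeed, $p$ commutes with $\mathcal D_\lambda$, and $|\mathcal D_\lambda|\ge1/2$ on the $2$-skeleton, so the cycle for $\beta[p]$ comes from a cycle over $\mathcal I_3$. Over the cube centered at $a$, this cycle is the sum of the Bott cycle $p_a\otimes\sum(a_j-\lambda_j)c_j$ and a uniformly invertible part. These Bott classes generate $h(\mathcal I_3)$.

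Now take $R_\lambda$ from Lemma \ref{edges}. Since $\mathcal D_\lambda^2=\sum_j(x_j-\lambda_j)^2$ and $\mathcal D_\lambda R_\lambda$ is bounded, cutting $R_\lambda$ off continuously at distance $k$ from $\lambda$ changes it by $O(1/k)$. So $R\in\cT_1\otimes\Cl$. The restriction of our cycle to the $1$-skeleton therefore has an invertible compact perturbation, and $\beta[P]$ vanishes in $h(\cT_1)$. By exactness it vanishes in $h(\cT_2)$, and so it comes from $h(\mathcal I_3)$. As $\beta$ is injective, $[P]$ comes from $KO_0(D)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}(ii)]
We may assume that $\delta=\|[U,V]\|$ is small. For smooth $f$ on $\T^2$ put $\Phi(f)=\frac12\sum\hat f(j,k)(U^jV^k+V^kU^j)$. This map preserves adjoints, and it is multiplicative up to $O(\delta)$ on fixed functions. The Bott index is half the signature of $\sum\Phi(b_j)\otimes\sigma_j$, where the $\sigma_j$ are the Pauli matrices and $b:\T^2\to\R^3\setminus\{0\}$ is a fixed smooth map of degree one. For small $\delta$, homotopy invariance makes the choice of $b$ irrelevant.

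Embed the torus in $\C\times\R$ by $p(u,v)=((3+\Re v)u,\Im v)$, and let $X=\Phi(p)$. The image $\Sigma$ of $p$ is the zero set of $Q(y)=(|y|^2+8)^2-36(y_1^2+y_2^2)$, whose gradient does not vanish on $\Sigma$. We have $\delta(X)=O(\delta)$ and $Q(X)=O(\delta)$.

If $L_\lambda$ is singular, then squaring it shows that some unit vector $\xi$ has $(X_j-\lambda_j)\xi=O(\delta^{1/2})$ for all $j$. Hence $Q(\lambda)=O(\delta^{1/2})$, and $\lambda$ lies within $C\delta^{1/2}$ of $\Sigma$. The complement of this neighborhood has two components. On the outer one, $L_\lambda$ has signature zero. The inner one contains $\lambda_0=(3,0,0)$, and $p-\lambda_0$ has degree $\pm1$, so the signature there vanishes with the Bott index. Every point is within $C\delta^{1/2}$ of one of these components, so $\kappa(X)\le C\delta^{1/2}$.

Theorem \ref{triples}(ii) gives a commuting triple $X'$ within $C\delta^{1/2}$ of $X$. Since $Q(X')=O(\delta^{1/2})$, we may move its joint spectrum onto $\Sigma$. Then $X'=p(U',V')$ for commuting unitaries $U',V'$. The identities
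\[\Re V=\tfrac16\Big(\sum_jX_j^2-10\Big),\qquad\Im V=X_3,\qquad U=(X_1+iX_2)(3+\Re V)^{-1}\]
hold up to $O(\delta)$, and they hold exactly for $U',V',X'$. So $\|U'-U\|$ and $\|V'-V\|$ are at most $C\delta^{1/2}$.
\end{proof}

\end{document}
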